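\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathbf m}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}

\begin{document}

\title[The non-elliptic Schr\"odinger maximal function on the torus]{Sharp Sobolev exponents for the non-elliptic Schr\"odinger maximal function on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge2$. We determine the critical Sobolev exponent in Carleson's convergence problem for the non-elliptic Schr\"odinger equations on the standard torus $\T^d$. It equals $1-1/d$ in Lorentzian signature and $1$ in every other indefinite signature. In the Lorentzian case this improves the range $s>d/(d+1)$ given by the Strichartz estimates of Bourgain--Demeter, which is the limit of that method.
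\end{abstract}

\maketitle

\section{Introduction}

Fix integers $d\ge2$ and $1\le\nu\le d/2$, and put
\begin{equation}
Q(\xi)=\xi_1^2+\dots+\xi_{d-\nu}^2-\xi_{d-\nu+1}^2-\dots-\xi_d^2 .
\end{equation}
With $e(z)=e^{2\pi iz}$, the non-elliptic Schr\"odinger evolution on $\T^d=\R^d/\Z^d$ is
\begin{equation}
U_tf(x)=\sum_{k\in\Z^d}\widehat f(k)\,e\big(k\cdot x+tQ(k)\big).
\end{equation}
Carleson's problem asks for which $s$ one has $U_tf\to f$ almost everywhere as $t\to0$, for all $f\in H^s(\T^d)$. Our main result identifies the critical exponent as
\begin{equation}
s(d,\nu)=\begin{cases}1-\frac1d,&\nu=1,\\ 1,&\nu\ge2.\end{cases}
\end{equation}

\begin{theorem}\label{main}
If $s>s(d,\nu)$, then
\begin{equation}\label{maxest}
\Big\|\sup_{t}|U_tf|\Big\|_{L^2(\T^d)}\le C_{d,s}\|f\|_{H^s(\T^d)},
\end{equation}
and $U_tf\to f$ almost everywhere for every $f\in H^s(\T^d)$. If $0\le s<s(d,\nu)$, then there are $f\in H^s(\T^d)$ and $t_n\to0$ such that $\sup_n|U_{t_n}f|=\infty$ on a set of positive measure. For $d=2$ this failure also occurs at $s=1/2$.
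\end{theorem}

We do not decide the endpoint $s=s(d,\nu)$ when $d\ge3$.

For the elliptic equation on $\R^d$ the critical exponent is $d/(2(d+1))$, by work of Carleson \cite{Ca}, Dahlberg--Kenig \cite{DK}, Bourgain \cite{Bo16}, Du--Guth--Li \cite{DGL} and Du--Zhang \cite{DZ}. For the non-elliptic equations on $\R^d$ it is $1/2$; see Rogers--Vargas--Vega \cite{RVV}. For the elliptic equation on $\T^d$, Strichartz estimates give convergence when $s>d/(d+2)$ \cite{MV,WZ,CLS}. Cen--Gao--Zhang \cite{CGZ} and Gottlieb Fenves--Tan \cite{GT} recently showed that this exponent is optimal for $d\ge2$, while Demeter \cite{De} improved it for $d=1$.

We are not aware of an earlier determination of the exponent in the non-elliptic periodic case. The range $s>1$ is elementary. For $\nu=1$, Bourgain--Demeter \cite{BD17} proved essentially sharp Strichartz estimates. At frequency $N$ the $L^2\to L^r(\T^{d+1})$ norm is
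\[
N^{\frac12-\frac1r}+N^{\frac d2-\frac{d+2}r},
\]
up to a factor $N^\epsilon$. Passing to the supremum in $t$ costs $N^{2/r}$, and the best choice of $r$ gives $s>d/(d+1)$. Theorem~\ref{main} shows that, in contrast with the elliptic case, this is not optimal in any dimension $d\ge2$. (For $d=2$ the range $s>1/2$ is also within reach of Bourgain's level set method \cite{Bo93}. For $d\ge3$ the relevant level sets lie below the range of that method.)

To go further, we use the fact that the maximal function only sees a set of measure $N^{-2}$ in space-time. The positive part of Theorem~\ref{main} is a consequence of the next estimate.

\begin{theorem}\label{sparse}
Let $\nu=1$ and $N\ge2$. If $X\subset\T^{d+1}$ has measure at most $N^{-2}$ and $\operatorname{supp}\widehat f\subset[-N,N]^d$, then for every $\epsilon>0$,
\begin{equation}
\|U_tf\|_{L^2_{x,t}(X)}\lesssim_\epsilon N^{-\frac1d+\epsilon}\|f\|_{L^2(\T^d)}.
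\end{equation}
\end{theorem}

The proof rests on a decoupling inequality, for which we need some terminology. Throughout the paper,
\begin{equation}
p=\frac{2(d+2)}d,\qquad q=\frac{2d}{d-2}\quad(q=\infty\text{ if }d=2).
\end{equation}

\begin{definition}
A \emph{wave} is a finite sum $F(x,t)=\sum_\xi c_\xi e(\xi\cdot x+tQ(\xi))$ with frequencies $\xi\in\R^d$. We write $F_S$ for the part of the sum with $\xi\in S$, and $\|F\|_p^p$ for the mean value of $|F|^p$ over $\R^{d+1}$. A \emph{box of size $r$} is a set $\xi_0+L([-r,r]^d)$, where $L$ is a linear map preserving $Q$.
\end{definition}

\begin{theorem}\label{dec}
Let $\nu=1$, $\epsilon>0$ and $K_0\ge2$. There is $C_*=C_*(d,\epsilon,K_0)$ with the following property. For every wave $F$ with frequencies in a box of size $r$, there are $\lambda\in[K_0,C_*]$ and a partition $\mathcal P$ of the box into at most $C_*$ sets such that
\begin{equation}
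\|F\|_p\le \lambda^\epsilon\Big(\sum_{P\in\mathcal P}\|F_P\|_p^2\Big)^{1/2}.
\end{equation}
Each $P\in\mathcal P$ lies in a box of size $r/\lambda$ and is a disjoint union of at most $C_*$ convex sets.
\end{theorem}

The partition is allowed to depend on $F$. For the fixed partition into cubes there is a power loss, since the hyperbolic paraboloid contains lines \cite{BD17}. When $d=2$, closely related inequalities are due to Guth--Maldague--Oh \cite{GMO}; see also Demeter--Wu \cite{DW}. In that case there are just two null directions. For $d\ge3$ there is a continuum of them, and we handle this by a counting argument (Lemma~\ref{count}).

\subsection{Structure of the paper}
Section~\ref{s2} derives Theorem~\ref{main} from Theorem~\ref{sparse} and contains the counterexamples. In Section~\ref{s3} we deduce Theorem~\ref{sparse} from Theorem~\ref{dec}, by removing the parts of a solution that concentrate on slabs. This step is a form of the wave packet pruning of Guth--Maldague--Wang \cite{GMW}.

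Section~\ref{s4} lists the standard estimates used for Theorem~\ref{dec}. Section~\ref{s5} proves a multilinear estimate by the ball inflation method of Bourgain--Demeter \cite{BD15,BDguide}. In Section~\ref{s6} we combine it with the counting argument and the broad-narrow method of Bourgain--Guth \cite{BG}.

\subsection{Notation}
Implicit constants may depend on $d$. We write $A\lessapprox B$ if $A\lesssim_\epsilon N^\epsilon B$ for all $\epsilon>0$.

From Section~\ref{s3} on, $\nu=1$. We put $J=\operatorname{diag}(1,\dots,1,-1)$ and $Q(\xi,\eta)=\xi\cdot J\eta$. A vector $\xi$ is \emph{null} if $Q(\xi)=0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{lorentz}
Q(n,n')\ne0\quad\text{for linearly independent null vectors }n,n'.
\end{equation}
For $\omega\in S^{d-2}$ and $\xi=(\xi',\xi_d)$, we use the coordinates
\[
a_\omega=\omega\cdot\xi'+\xi_d,\qquad b_\omega=\omega\cdot\xi'-\xi_d,\qquad y_\omega=\xi'-(\omega\cdot\xi')\omega,
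\]
in which $Q=a_\omega b_\omega+|y_\omega|^2$. The set $\{b_\omega=c\}$ is a \emph{null hyperplane} with direction $\omega$. We attach to it the subspace
\[
V_{\omega,c}=\big\{\big((y,0)-tc(\omega,1),\,t\big):y\in\omega^\perp,\ t\in\R\big\}\subset\R^{d+1}.
\]
For $(x,t)\in V_{\omega,c}$ we have
\begin{equation}\label{slice}
\xi\cdot x+tQ(\xi)=y\cdot y_\omega+t|y_\omega|^2+t\,a_\omega(b_\omega-c).
\end{equation}

\section{Theorem~\ref{sparse} implies Theorem~\ref{main}}\label{s2}

\subsection{Linearizing the maximal function}
Suppose that $\operatorname{supp}\widehat f\subset[-N,N]^d$. Then $t\mapsto U_tf(x)$ is a trigonometric polynomial of degree at most $dN^2$. Hence
\[
\sup_t|U_tf(x)|^2\lesssim N^2\int_0^1|U_tf(x)|^2\,dt,
\]
and so $\|\sup_t|U_tf|\|_2\lesssim N\|f\|_2$ for every $\nu$.

Now let $\nu=1$. Choose a measurable $t(x)$ at which the supremum is attained, and put $X=\{(x,t):|t-t(x)|\le cN^{-2}\}$. If $c$ is small, Bernstein's inequality shows that $|U_tf(x)|$ is at least half of its supremum when $(x,t)\in X$. By Theorem~\ref{sparse},
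\[
\Big\|\sup_t|U_tf|\Big\|_2\lesssim N\|U_tf\|_{L^2(X)}\lessapprox N^{1-\frac1d}\|f\|_2 .
\]
Summing over dyadic frequency ranges gives \eqref{maxest}. It also shows that, for almost every $x$, the dyadic series for $U_tf(x)$ converges uniformly in $t$. Its sum is continuous in $t$, which proves the convergence statement.

\subsection{The counterexamples}

\begin{lemma}\label{stein}
Let $s\ge0$. Suppose that there are trigonometric polynomials $f_N$ and numbers $\lambda_N$ with
\[
\lambda_N\,\big|\{x:\sup_t|U_tf_N(x)|>\lambda_N\}\big|^{1/2}\big/\|f_N\|_{H^s}\to\infty .
\]
Then the divergence statement of Theorem~\ref{main} holds for $s$.
\end{lemma}

\begin{proof}
After halving $\lambda_N$, we may restrict $t$ to a finite subset of $(0,1]$ depending on $N$. Replace $f_N$ by $f_N(D_N\,\cdot)$, where $D_N$ is a positive integer. This divides the times by $D_N^2$, preserves the measure of the level set, and multiplies the $H^s$ norm by at most $D_N^s$. If $D_N\to\infty$ slowly enough, the ratio still tends to infinity.

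The times now form a sequence $t_n\to0$ for which $\sup_n|U_{t_n}(1-\Delta)^{-s/2}g|$ is not of weak type $(2,2)$. Stein's maximal principle \cite{St} states that a maximal operator formed from a sequence of bounded translation invariant operators on $L^2(\T^d)$ is of weak type $(2,2)$ if it is finite almost everywhere for every $g\in L^2$. The lemma follows.
\end{proof}

The examples use transport along null lines, as in \cite{RVV}, and Gauss sums, as in \cite{Bo16}.

\subsubsection*{Case 1. $\nu\ge2$}
Reorder the variables so that $Q=k_1^2-k_2^2+k_3^2-k_4^2+\cdots$. Let $\widehat f_N$ be the indicator function of the set of points $(a+1,a,b+N,b,0,\dots,0)$ with $1\le a,b\le N$. Then
\[
|U_tf_N(x)|=\Big|\sum_{a=1}^Ne\big(a(x_1+x_2+2t)\big)\Big|\,\Big|\sum_{b=1}^Ne\big(b(x_3+x_4+2Nt)\big)\Big| .
\]
For every $x$ we can choose $t$ so that $x_3+x_4+2Nt\in\Z$ and $x_1+x_2+2t$ is within $1/(2N)$ of $\Z$. Thus $\sup_t|U_tf_N|\gtrsim N^2$ everywhere, while $\|f_N\|_{H^s}\lesssim N^{1+s}$. Lemma~\ref{stein} applies for all $s<1$.

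\subsubsection*{Case 2. $\nu=1$}
Let $\widehat f_N$ be the indicator function of the set of points $(y,a+1,a)$ with $y\in\{1,\dots,N\}^{d-2}$ and $1\le a\le N$. With $\theta=x_{d-1}+x_d$,
\[
|U_tf_N(x)|=\Big|\sum_{a=1}^Ne\big(a(\theta+2t)\big)\Big|\prod_{i=1}^{d-2}\Big|\sum_{y=1}^Ne(yx_i+ty^2)\Big| .
\]
Put $P=N^{1-1/d}$. For an odd prime $m\in[P,2P]$, let $E_m$ be the set of $x$ such that $(x_1,\dots,x_{d-2},\theta)$ is within $c/N$, in each coordinate, of a point $b/m$ with $b\in\Z^{d-1}$ and $m\nmid b_{d-1}$.

For $x\in E_m$ take $t=r/m$, where $2r\equiv-b_{d-1}\pmod m$. The first sum is then $\gtrsim N$. Complete quadratic Gauss sums modulo $m$ have modulus $\sqrt m$, and incomplete ones are $O(\sqrt m\log m)$. Since $m\log m=o(N)$, summation by parts shows that each of the other sums is $\gtrsim N/\sqrt m$. Therefore
\[
\sup_t|U_tf_N|\gtrsim N^{d-1}P^{-(d-2)/2}=N^{1-1/d}\|f_N\|_2\quad\text{on }\textstyle\bigcup_mE_m .
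\]

We have $|E_m|\sim(P/N)^{d-1}=P^{-1}$. For $m\ne m'$, the Chinese remainder theorem shows that $O(P^2/N)$ pairs of fractions $b/m,\,b'/m'\in\T$ are within $2c/N$ of each other. Hence $|E_m\cap E_{m'}|\lesssim(P/N)^{2(d-1)}=P^{-2}$. There are $\sim P/\log P$ primes $m$, so Cauchy--Schwarz gives $|\bigcup_mE_m|\gtrsim1/\log N$. Lemma~\ref{stein} applies for all $s<1-1/d$.

Finally, if $d=2$, take $f_N=\sum_{a=1}^Na^{-1}e((a+1)x_1+ax_2)$. Then $\sup_t|U_tf_N|\ge\log N$ everywhere, and $\|f_N\|_{H^{1/2}}\lesssim(\log N)^{1/2}$. This gives the endpoint statement.

\section{Reduction to Theorem~\ref{dec}}\label{s3}

In this section we prove Theorem~\ref{sparse}, assuming Theorem~\ref{dec}. A \emph{solution} is a function $u(x,t)=U_tf(x)$ with $f\in L^2(\T^d)$. Norms are taken on $\T^{d+1}$, and $h_S$ denotes the Fourier projection of $h$ in $x$ onto $S\cap\Z^d$. Put
\begin{equation}
\Phi=N^{1-2/d},\qquad \Omega_N=[-N,N]^d .
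\end{equation}

\subsection{Null hyperplanes and slabs}
A \emph{null direction} is a primitive null vector $n\in\Z^d$ whose last coordinate is positive. We use indices $j=(n_j,c_j)$, where $n_j$ is a null direction and $c_j\in\Z$. Define
\[
\Pi_j=\{k\in\Z^d:Q(n_j,k)=c_j\},\qquad \mathbf v_j=(n_j,2c_j),\qquad \theta_j=\mathbf v_j\cdot(x,t)\in\T .
\]
The set $\Pi_j$ is a disjoint union of lines $\ell=k+\Z n_j$, and $Q(k+an_j)=Q(k)+2ac_j$ on each of them. So for a solution $u$, each $u_\ell$ is a character times a function of $\theta_j$. Set
\begin{equation}
G_j=\sum_{\ell\subset\Pi_j}|u_\ell|^2,\qquad [u]=\sup_j\|G_j\|_\infty^{1/2}.
\end{equation}
Then $G_j$ is a function of $\theta_j$, and $[\,\cdot\,]$ is a seminorm. If $u$ has frequencies in $\Omega_N$ and $\|u\|_2\le1$, then $G_j$ is a trigonometric polynomial in $\theta_j$ of degree at most $2N/|n_j|_\infty$, and $G_j\le1+2N/|n_j|_\infty$.

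A \emph{$j$-slab} is a set $\Sigma_j=\{\theta_j\in E\}$ with $E\subset\T$ measurable.

\begin{lemma}\label{basic}
Let $u$ be a solution.
\begin{enumerate}
\item If $\Omega\subset\Omega_N$ is convex, then $[u_\Omega]\lesssim[u]\log N$.
\item If $u$ has frequencies in $\Omega_N$ and $\Sigma_j$ is a $j$-slab, then
\[
\|\one_{\Sigma_j}u_{\Pi_j}\|_r\lessapprox\|\one_{\Sigma_j}G_j^{1/2}\|_r\qquad(2\le r\le q),
\]
with equality for $r=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $\Omega$ meets each line in an interval of $O(N)$ points. The corresponding Dirichlet kernels in $\theta_j$ have the common majorant $C\min(N,|\theta|^{-1})$. Apply Minkowski's inequality.

(2) The set $\Pi_j$ lies in a null hyperplane $\{b_\omega=c\}$, and $\theta_j$ is constant along $V_{\omega,c}$. The coordinate $y_\omega$ takes a constant value $y_\ell$ on each line $\ell\subset\Pi_j$, and different lines give different values. These values are $1$-separated, because $|y_\ell-y_{\ell'}|^2=Q(k-k')\in\Z$ for $k\in\ell$ and $k'\in\ell'$.

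By \eqref{slice}, the restriction of $u_{\Pi_j}$ to $z+V_{\omega,c}$ is $\sum_\ell u_\ell(z)e(y\cdot y_\ell+t|y_\ell|^2)$. The discrete restriction theorem of \cite{BD15} concerns $1$-separated points in a ball of radius $O(N)$ in $\R^{d-2}$. It states that the mean $L^r$ norm of this sum is $\lessapprox(\sum_\ell|u_\ell(z)|^2)^{1/2}$ for $2\le r\le q$. (If $d=2$, the sum has one term.) Now take the $L^r$ norm over $z\in\Sigma_j$. For $r=2$ the terms are orthogonal.
\end{proof}

Given a $j$-slab $\Sigma_j$, define
\begin{equation}
T_jh(x,t)=\one_{\Sigma_j}h_{\Pi_j}=\one_{\Sigma_j}(x,t)\int_0^1h(x+aJn_j,t)e(-c_ja)\,da .
\end{equation}
Since $\Sigma_j$ is invariant under translation along $Jn_j$, the operator $T_j$ is an orthogonal projection on $L^2$. It is a contraction on $L^\infty$, and it maps solutions to solutions with frequencies in $\Pi_j$.

\begin{lemma}[Almost orthogonality]\label{bessel}
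If $n_i\ne n_j$, then
\begin{equation}\label{cross}
\|(\one_{\Sigma_j}h)_{\Pi_i}\|_2\le|\Sigma_j|^{1/2}\|h\|_2 .
\end{equation}
For a finite family of slabs with distinct indices and $\sum_j|\Sigma_j|\le1$,
\begin{equation}\label{orth}
\Big\|\sum_jT_jh_j\Big\|_2^2\le2\sum_j\|h_j\|_2^2,\qquad\sum_j\|T_jh\|_2^2\le2\|h\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
Split the space-time spectrum of $h$ into cosets of $\Z\mathbf v_j$. Each part is a character times a function of $\theta_j$. By \eqref{lorentz}, each coset contains at most one point whose spatial component lies in $\Pi_i$. Cauchy--Schwarz for this single Fourier coefficient gives \eqref{cross}.

If $i\ne j$ and $n_i=n_j$, then $T_iT_j=0$. If $n_i\ne n_j$, then \eqref{cross} gives
\[
|\langle T_ih_i,T_jh_j\rangle|=|\langle(T_ih_i)_{\Pi_j},(T_jh_j)_{\Pi_i}\rangle|\le|\Sigma_i|^{1/2}|\Sigma_j|^{1/2}\|h_i\|_2\|h_j\|_2 .
\]
This proves the first inequality in \eqref{orth}. The second is its dual.
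\end{proof}

\begin{lemma}[Independence]\label{indep}
Let $h$ be a solution with frequencies in $\Pi_j$.
\begin{enumerate}
\item If $n\ne n_j$ is a null direction and $\phi$ is a bounded function of $(n\cdot x,t)\in\T^2$, then $\int|h|^2\phi=\|h\|_2^2\int\phi$.
\item If $n_j,n_i,n_l$ are distinct, then $\int_{\Sigma_i\cap\Sigma_l}|h|^2\le2|\Sigma_i||\Sigma_l|\,\|h\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The frequencies of $|h|^2$ are $(k-k',Q(k)-Q(k'))$ with $k,k'\in\Pi_j$. By \eqref{lorentz}, $k-k'\in\Z n$ forces $k=k'$.

(2) Split the space-time spectrum of $h$ into cosets of $\Z\mathbf v_i+\Z\mathbf v_l$. The parts are orthogonal on $\Sigma_i\cap\Sigma_l$, and this set has measure $|\Sigma_i||\Sigma_l|$. So it suffices to show that each part has at most two terms.

The space-time frequencies of one part lie on a line. Its spatial direction $\zeta\ne0$ belongs to $\operatorname{span}(n_i,n_l)$ and satisfies $Q(n_j,\zeta)=0$. By \eqref{lorentz}, the only null vectors in this span are the multiples of $n_i$ and $n_l$, and $\zeta$ is not one of them. Hence $Q(\zeta)\ne0$, and the line meets the graph of $Q$ in at most two points.
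\end{proof}

\subsection{Pruning}

\begin{proposition}\label{prune}
Let $u$ be a solution with frequencies in $\Omega_N$ and $\|u\|_2\le1$. Then $u=v+w'+w''$, where $v$ is a solution and
\begin{equation}
\|v\|_2\le3,\qquad [v]\lesssim\Phi^{1/2},\qquad\|w'\|_r\lessapprox[u]^{1-\frac2r}\ \ (2\le r\le q),\qquad\|w''\|_p\lessapprox\Phi^{\frac1{d+2}} .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The size of the slabs.} Let $\Lambda\ge4$. Only finitely many of the sets $\{G_j>\Lambda\}$ are nonempty, and
\begin{equation}\label{total}
\sum_j|\{G_j>\Lambda\}|\le2/\Lambda .
\end{equation}
Indeed, if sub-slabs of these sets have total measure $\sigma\le1$, then $\Lambda\sigma\le\sum_j\|T_ju\|_2^2\le2$ by \eqref{orth}.

Let $\Lambda\ge8\Phi$. If $\max G_j>\Lambda$, Bernstein's inequality gives $|\{G_j>\Lambda/2\}|\gtrsim|n_j|/N$. Hence
\begin{equation}\label{heights}
\sum_{j:\,\max G_j>\Lambda}|n_j|\lesssim N/\Lambda .
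\end{equation}
Let $D$ be the number of distinct directions that occur in this sum. Then
\begin{equation}\label{D}
D^2\lesssim\Phi\Lambda .
\end{equation}
For $d=2$ this is clear, since $D\le2$. For $d=3$ there are $O(H)$ primitive Pythagorean triples of size at most $H$, so $D^2\lesssim N/\Lambda\le N^{2/3}=\Phi^2$. For $d\ge4$ we have $\Phi\ge N^{1/2}$, so $D\lesssim N/\Lambda\le\Phi$.

\emph{Step 2. The function $v$.} Take $\Sigma_j=\{G_j>8\Phi\}$, and put $w=\sum_jT_ju$ and $v=u-w$. By \eqref{orth}, $\|w\|_2\le2$. For any index $i$,
\[
v_{\Pi_i}=(1-\one_{\Sigma_i})u_{\Pi_i}-\sum_{j:\,n_j\ne n_i}(T_ju)_{\Pi_i}.
\]
Consider the square function over the lines of $\Pi_i$. For the first term it is at most $(8\Phi)^{1/2}$. Each $(T_ju)_{\Pi_i}$ has at most one frequency on each line of $\Pi_i$, so its square function equals its $L^2$ norm. By \eqref{cross}, these norms add up to at most $\sum_j|\Sigma_j|^{1/2}\|T_ju\|_2\le\sqrt2$. Thus $[v]\lesssim\Phi^{1/2}$.

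\emph{Step 3. The function $w'$.} Split $w$ into $O(\log N)$ parts according to the dyadic size of $G_j$. It is enough to treat one part. So we fix $8\Phi\le\Lambda\le[u]^2\le2N+1$ and change notation to
\[
\Sigma_j=\{\Lambda<G_j\le2\Lambda\},\qquad w_j=T_ju,\qquad w=\sum_jw_j .
\]
By \eqref{total} and Lemma~\ref{basic},
\begin{equation}\label{lr}
\Big(\sum_j\|w_j\|_r^r\Big)^{1/r}\lessapprox\Lambda^{\frac12-\frac1r}\qquad(2\le r\le q).
\end{equation}
Define the multiplicities $\m=\sum_j\one_{\Sigma_j}$ and $\m_n=\sum_{j:\,n_j=n}\one_{\Sigma_j}$. Set $w'=w\one_{\{\m=1\}}$ and $w''=w\one_{\{\m\ge2\}}$. The bound for $w'$ follows from \eqref{lr}.

\emph{Step 4. Overlaps of slabs with the same direction.} Fix $j$, and put $n=n_j$. Conditionally on $\theta_j=\theta$, the variable $t$ is uniform on $\T$. On $\Sigma_j$ we have
\[
\m_n-1=\sum_{i\ne j,\ n_i=n}\one_{E_i}(\theta+h_it),\qquad h_i=2(c_i-c_j),
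\]
where $\Sigma_i=\{\theta_i\in E_i\}$. The $h_i$ are distinct nonzero integers of size $O(N^2)$. By \eqref{heights} there are $O(N)$ terms, and each $E_i$ is a union of $O(N)$ arcs.

Expand each $\one_{E_i}$ in a Fourier series. The constant terms add up to at most $2/\Lambda$. The frequencies above $N^{10}$ contribute $O(N^{-3})$ in $L^2_t$. In what remains, each frequency in $t$ arises from $\lessapprox1$ indices $i$, by the divisor bound. Parseval's identity therefore gives
\begin{equation}\label{parallel}
\mathbb E\big[(\m_n-1)^2\,\big|\,\theta_j\big]\lessapprox\Lambda^{-1}\quad\text{on }\Sigma_j .
\end{equation}
Let $w^{(n)}=\sum_{j:\,n_j=n}w_j$. Multiplication by a function of $(n\cdot x,t)$ preserves each frequency line of direction $n$. So
\[
\int(\m_n-1)^2|w^{(n)}|^2=\sum_{j:\,n_j=n}\int_{\Sigma_j}(\m_n-1)^2G_j .
\]
From \eqref{parallel} and \eqref{total} we obtain
\begin{equation}\label{parallel2}
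\sum_n\int(\m_n-1)^2|w^{(n)}|^2\lessapprox\Lambda^{-1},\qquad\sum_n\int\m_n(\m_n-1)^2\lessapprox\Lambda^{-2}.
\end{equation}

\emph{Step 5. Overlaps of slabs with different directions.} Fix $j$, and let $Z$ be the number of directions $n\ne n_j$ with $\m_n=1$. By H\"older's inequality and $Z\le D$,
\[
(\m-\m_{n_j})^3\lesssim Z+D\,Z(Z-1)+D^2\sum_{n\ne n_j}\m_n(\m_n-1)^2 .
\]
Integrate this against $|w_j|^2$. For the first term use Lemma~\ref{indep}(1) and \eqref{total}. For the second use Lemma~\ref{indep}(2) and \eqref{total}. For the third use Lemma~\ref{indep}(1) and \eqref{parallel2}. Together with \eqref{D}, this gives
\begin{equation}\label{transverse}
\int(\m-\m_{n_j})^3|w_j|^2\lessapprox\big(\Lambda^{-1}+D^2\Lambda^{-2}\big)\|w_j\|_2^2\lesssim\frac\Phi\Lambda\|w_j\|_2^2 .
\end{equation}

\emph{Step 6. The function $w''$.} Let $Y_M=\{M\le\m<2M\}$, where $2\le M\lesssim N$ is dyadic. At a point of $Y_M$, at most one direction $n$ has $\m_n>\m/2$, and for it $\m_n-1\ge M/4$. For every $j$ with any other direction, $\m-\m_{n_j}\ge M/2$. Applying Cauchy--Schwarz to the latter terms, we find
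\[
M^2|w|^2\lesssim\sum_n(\m_n-1)^2|w^{(n)}|^2+\sum_j(\m-\m_{n_j})^3|w_j|^2\quad\text{on }Y_M .
\]
So by \eqref{parallel2} and \eqref{transverse},
\begin{equation}\label{L2}
\|w\|_{L^2(Y_M)}\lessapprox M^{-1}(\Phi/\Lambda)^{1/2}.
\end{equation}

The operator $(h_j)\mapsto\one_{Y_M}\sum_jT_jh_j$ has norm at most $\sqrt2$ from $\ell^2L^2$ to $L^2$, and at most $2M$ from $\ell^\infty L^\infty$ to $L^\infty$. Since $T_jw_j=w_j$, interpolation and \eqref{lr} give
\begin{equation}\label{Lq}
\|w\|_{L^q(Y_M)}\lessapprox M^{2/d}\Lambda^{1/d}.
\end{equation}
Finally, $\|w\|_p\le\|w\|_2^{2/(d+2)}\|w\|_q^{d/(d+2)}$ on $Y_M$. Inserting \eqref{L2} and \eqref{Lq} yields $\|w\|_{L^p(Y_M)}\lessapprox\Phi^{1/(d+2)}$. It remains to sum over $M$.
\end{proof}

\subsection{A Strichartz estimate for pruned solutions}
By Lemma~\ref{basic}(1), we can fix $A=C\Phi^{1/2}\log N$ so that the function $v$ of Proposition~\ref{prune} satisfies $[v_\Omega]\le A$ for every convex $\Omega\subset\Omega_N$.

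\begin{proposition}\label{strich}
If a solution $u$ has frequencies in $\Omega_N$, $\|u\|_2\le1$ and $[u]\le A$, then $\|u\|_p\lessapprox\Phi^{1/(d+2)}$.
\end{proposition}

\begin{proof}
Let $\mathfrak S(r)$ be the supremum of $\|u\|_p$ over those $u$ as in the statement whose frequencies also lie in a box of size $r$. Fix $\epsilon>0$. Put $Z_0=C_\epsilon N^\epsilon\Phi^{1/(d+2)}$, with $C_\epsilon$ large.

Suppose that $r\le r_0:=1/(4d)$. Any two frequencies then satisfy $|Q(k-k')|<1$, and so $Q(k-k')=0$. By \eqref{lorentz}, all the frequencies lie on one null line. Hence $|u|\le[u]$, and $\mathfrak S(r)\le A^{1-2/p}\le Z_0$.

For $r>r_0$, apply Theorem~\ref{dec} with $K_0^\epsilon\ge8$. Put $\mu_P=\|u_P\|_2+C_*^{-1/2}$, so that $\sum_P\mu_P^2\le4$. The frequencies of $u_P$ lie in the intersection $\Omega$ of $\Omega_N$ with a box of size $r/\lambda$. By Lemma~\ref{basic}(1), $[u_P/\mu_P]\lesssim_\epsilon A\log N$. Apply Proposition~\ref{prune} to $u_P/\mu_P$ and project onto $\Omega$:
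\[
u_P/\mu_P=v_\Omega+(w'+w'')_\Omega .
\]
The choice of $A$ gives $\|v_\Omega\|_p\le3\mathfrak S(r/\lambda)$. The set $\Omega$ is an intersection of $4d$ half-spaces, so the projection onto it has norm $O(1)$ on $L^p$, by the theorem of M.~Riesz. Hence the second term has $L^p$ norm at most $Z_0$. It follows that
\[
\|u\|_p\le2\lambda^\epsilon\big(3\mathfrak S(r/\lambda)+Z_0\big)\le\lambda^{2\epsilon}\max\big(\mathfrak S(r/\lambda),Z_0\big).
\]
By induction, $\mathfrak S(r)\le(C_*r/r_0)^{2\epsilon}Z_0$ for all $r\ge r_0/C_*$. Take $r=N$.
\end{proof}

\subsection{Proof of Theorem~\ref{sparse} assuming Theorem~\ref{dec}}
Let $\|f\|_2=1$. Apply Proposition~\ref{prune} to $u=U_tf$, and project the three terms onto $\Omega_N$. This projection has norm $\lessapprox1$ on every $L^r$, and $[u]^2\le2N+1$. With Proposition~\ref{strich}, we obtain
\[
u=h_1+h_2,\qquad\|h_1\|_p\lessapprox\Phi^{\frac1{d+2}},\qquad\|h_2\|_q\lessapprox N^{\frac1d},
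\]
where $h_1=(v+w'')_{\Omega_N}$ and $h_2=w'_{\Omega_N}$. By H\"older's inequality,
\[
\|u\|_{L^2(X)}\lessapprox(\Phi|X|)^{\frac1{d+2}}+(N|X|)^{\frac1d}\le2N^{-\frac1d}.
\]
This proves Theorem~\ref{sparse}.

\section{Preliminaries for the proof of Theorem~\ref{dec}}\label{s4}

The substitution $\xi=\xi_0+rL\eta$ changes $|F|$ only by a linear change of $(x,t)$, and this preserves mean values. So in Theorem~\ref{dec} we may take the box to be $[-1,1]^d$. From now on, all waves have frequencies in this cube.

\subsection{Local norms}
For dyadic $\rho\ge1$, let $\cD_\rho$ be the set of half-open dyadic cubes of side $1/\rho$ that meet $[-1,1]^d$. Let $W_R$ be the probability density on $\R^{d+1}$ proportional to $(1+|z|/R)^{-100d}$. Define the following functions of $z=(x,t)$:
\begin{equation}
\|G\|_{r,R}=(|G|^r*W_R)^{1/r},\qquad S_{\rho,R}(G)=\Big(\sum_{\tau\in\cD_\rho}\|G_\tau\|_{p,R}^2\Big)^{1/2}.
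\end{equation}
Inequalities between such functions are meant pointwise.

If $\rho\le R$, then $W_\rho*W_R\sim W_R$. The same holds with $W_\rho$ replaced by the normalized indicator function of $B(0,\rho)$. By Minkowski's inequality,
\begin{equation}\label{mink}
\Big(\Big(\sum_i\|G_i\|_{p,\rho}^2\Big)^{p/2}*W_R\Big)^{1/p}\lesssim\Big(\sum_i\|G_i\|_{p,R}^2\Big)^{1/2}\qquad(\rho\le R).
\end{equation}

\subsection{Some standard estimates}

\begin{lemma}\label{std}
Let $G$ be a wave.
\begin{enumerate}
\item If $\tau\in\cD_\rho$, then $\sup_{B(z,\rho)}|G_\tau|\lesssim\|G_\tau\|_{2,\rho}(z)$.
\item If $\mathcal T\subset\cD_\rho$, $R\ge\rho$ and $r\in\{2,p\}$, then
\[
\Big\|\sum_{\tau\in\mathcal T}G_\tau\Big\|_{r,R}\lesssim(\#\mathcal T)^{1-\frac2r}\Big(\sum_{\tau\in\mathcal T}\|G_\tau\|_{r,R}^r\Big)^{1/r}.
\]
\item Let $G=\sum_iG_i$, where all the frequencies satisfy $|b_\omega-c|\le\delta^2$. Suppose that the images under $y_\omega$ of the frequency sets of the $G_i$ have diameter $O(\delta)$, and that each $\delta$-ball meets $O(1)$ of these images. Then
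\[
\|G\|_{p,R}\lesssim_\epsilon\delta^{-\epsilon}\Big(\sum_i\|G_i\|_{p,R}^2\Big)^{1/2}\qquad(R\ge\delta^{-2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Bernstein's inequality. For (2) and (3), multiply $G$ by a Schwartz function adapted to a ball of radius $R$, with Fourier support in $B(0,1/R)$. We apply the corresponding inequality on $\R^{d+1}$, and then average over the ball by \eqref{mink}.

For (2), the inequality on $\R^{d+1}$ follows by interpolating Plancherel's theorem with the trivial $L^\infty$ bound. For (3), restrict to the translates of $V_{\omega,c}$. By \eqref{slice}, the restriction has Fourier support within $O(\delta^2)$ of the elliptic paraboloid over $\R^{d-2}$. The theorem of \cite{BD15} gives $\ell^2$ decoupling of such functions into caps of diameter $\delta$, with loss $\delta^{-\epsilon}$, in $L^r$ for $2\le r\le q$. Since $p\le q$, Fubini's theorem and Minkowski's inequality finish the proof. (For $d=2$ there are $O(1)$ terms.)
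\end{proof}

We also use Guth's endpoint form \cite{Gu} of the multilinear Kakeya inequality of Bennett--Carbery--Tao \cite{BCT}. Let $\mathbb T_0,\dots,\mathbb T_k$ be finite families of infinite tubes of radius $\sigma$ in $\R^{k+1}$. Suppose that, whenever one tube is chosen from each family, the unit directions have determinant at least $\eta$ in modulus. Then for all $c_T\ge0$,
\begin{equation}\label{MK}
\int\prod_{i=0}^k\Big(\sum_{T\in\mathbb T_i}c_T\one_T\Big)^{1/k}\lesssim_\eta\sigma^{k+1}\prod_{i=0}^k\Big(\sum_{T\in\mathbb T_i}c_T\Big)^{1/k}.
\end{equation}

\subsection{Degenerate planes}
Let $\Pi\subset\R^d$ be an affine plane of dimension $k\ge1$. Write $\Pi_0$ for its direction space and $\pi$ for the orthogonal projection onto $\Pi_0$. Put
\[
\kappa(\Pi)=\det(\pi J|_{\Pi_0})=1-2|\pi e_d|^2 .
\]

\begin{lemma}\label{degen}
If $|\kappa(\Pi)|\le1/2$, then there is $\omega$ such that $|b_\omega(\zeta)|\lesssim|\kappa(\Pi)||\zeta|$ for all $\zeta\in\Pi_0$.
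\end{lemma}

\begin{proof}
Let $\kappa=\kappa(\Pi)$ and $n=\pi e_d/|\pi e_d|$. Then $\pi Jn=\kappa n$, so $|Q(n,\zeta)|\le|\kappa||\zeta|$ for $\zeta\in\Pi_0$. The last coordinate of $n$ is $((1-\kappa)/2)^{1/2}$. Hence $\sqrt2\,n=(\omega,1)+O(|\kappa|)$ for some unit vector $\omega$. Since $b_\omega(\zeta)=Q((\omega,1),\zeta)$, the lemma follows.
\end{proof}

\section{Multilinear estimate near a nondegenerate plane}\label{s5}

Let $\Pi$ be a $k$-plane, $1\le k\le d$. We call $\tau_0,\dots,\tau_k\in\cD_\rho$ \emph{$\eta$-transverse} if
\[
|\kappa(\Pi)\det(\xi_1-\xi_0,\dots,\xi_k-\xi_0)|\ge\eta
\]
whenever $\xi_i\in\Pi$ and $\operatorname{dist}(\xi_i,\tau_i)\le1/\rho$. The determinant is taken in $\Pi_0$.

\begin{proposition}\label{multi}
Let $\rho\ge2$ be dyadic, let $m\ge1$, and put $\rho_j=\rho^{2^j}$. Suppose that the frequencies of $G$ lie within $1/\rho_m$ of $\Pi$, and that $\tau_0,\dots,\tau_k\in\cD_\rho$ are $\eta$-transverse. Then for $R\ge\rho_m$,
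\begin{equation}
\Big(\Big(\prod_{i=0}^k\|G_{\tau_i}\|_{2,\rho}^{\frac p{k+1}}\Big)*W_R\Big)^{1/p}\lesssim_\eta S_{\rho_m,R}(G)^{2^{-m}}\prod_{j=0}^{m-1}S_{\rho_j,R}(G)^{2^{-j-1}}.
\end{equation}
The implicit constant does not depend on $m$.
\end{proposition}

\begin{proof}
Put $\bar p=pd/(d+1)$, so that $1/\bar p$ is the average of $1/2$ and $1/p$. For dyadic $\sigma\ge\rho$ define
\[
A_r(\sigma,R')=\prod_{i=0}^k\Big(\sum_{\theta\in\cD_\sigma,\ \theta\subset\tau_i}\|G_\theta\|_{r,R'}^2\Big)^{\frac1{2(k+1)}},\qquad \mathfrak a(\sigma)=\big(A_2(\sigma,\sigma)^p*W_R\big)^{1/p}.
\]
We must bound $\mathfrak a(\rho)$. Let $\sigma=\rho_j$ with $j<m$. We first prove the ball inflation inequality
\begin{equation}\label{inflate}
\frac1{|B|}\int_BA_{\bar p}(\sigma,\sigma)^p\lesssim_\eta A_{\bar p}(\sigma,\sigma^2)(z)^p,\qquad B=B(z,\sigma^2).
\end{equation}

For each $\theta$ with $G_\theta\ne0$, choose $\xi_\theta\in\Pi$ within $\sigma^{-2}$ of $\theta$. Let
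\[
V_\theta=\{(x,t):\pi(x+2tJ\xi_\theta)=0\}.
\]
For a frequency $\xi$ of $G_\theta$, the phases at $\xi$ and at $\xi_\theta$ differ by $(x+2tJ\xi_\theta)\cdot(\xi-\xi_\theta)+tQ(\xi-\xi_\theta)$. This is $O(1)$ on $V_\theta\cap B(0,\sigma^2)$. So $G_\theta$ is reproduced by convolution with a modulated Schwartz density on $V_\theta$ at scale $\sigma^2$. Let $\mu_\theta$ be the probability measure on $V_\theta$ with density proportional to $(1+|v|/\sigma^2)^{-200d}$. By H\"older's inequality,
\[
\|G_\theta\|_{\bar p,\sigma}^{\bar p}\lesssim g_\theta:=|G_\theta|^{\bar p}*W_\sigma*\mu_\theta .
\]
The function $g_\theta$ changes by a bounded factor under translations of length $O(\sigma)$, and under translations in $V_\theta$ of length $O(\sigma^2)$. Its average over a fixed dilate of $B$ is $O(\beta_\theta)$, where $\beta_\theta=\|G_\theta\|_{\bar p,\sigma^2}^{\bar p}(z)$. Hence on $B$,
\[
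g_\theta(x,t)\le\beta_\theta\sum_Tc_T\one_T(\pi x,t),\qquad\sum_Tc_T\lesssim\sigma^k,
\]
where the $T$ are tubes of radius $\sigma$ in $\Pi_0\times\R$ with direction $(-2\pi J\xi_\theta,1)$. If $\theta_i\subset\tau_i$, the determinant of these $k+1$ directions is $\pm2^k\kappa(\Pi)\det(\xi_{\theta_i}-\xi_{\theta_0})_{i=1}^k$. So \eqref{MK} is applicable.

Put $s_i=\sum_{\theta\subset\tau_i}\beta_\theta^{2/\bar p}$. Since $\bar p\ge2$, Jensen's inequality gives
\[
\sum_{\theta\subset\tau_i}g_\theta^{2/\bar p}\le s_i\,h_i^{2/\bar p},\qquad h_i:=\sum_{\theta\subset\tau_i}\frac{\beta_\theta^{2/\bar p}}{s_i}\,\frac{g_\theta}{\beta_\theta}.
\]
By \eqref{MK}, the average of $\prod_ih_i^{1/k}$ over $B$ is $O_\eta(1)$. Since
\[
\frac p{\bar p(k+1)}=\frac{d+1}{d(k+1)}\le\frac1k,
\]
H\"older's inequality now gives \eqref{inflate}.

By H\"older's inequality again, $A_2\le A_{\bar p}\le A_2^{1/2}A_p^{1/2}$. By Lemma~\ref{std}(2), $A_2(\sigma,\sigma^2)\lesssim A_2(\sigma^2,\sigma^2)$. Convolve \eqref{inflate} with $W_R$, and use Cauchy--Schwarz and \eqref{mink}. The result is
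\[
\mathfrak a(\sigma)\le C_\eta\,\mathfrak a(\sigma^2)^{1/2}S_{\sigma,R}(G)^{1/2}.
\]
Iterate this $m$ times, and finish with $\mathfrak a(\rho_m)\lesssim S_{\rho_m,R}(G)$. The factors $C_\eta$ accumulate to at most $C_\eta^2$.
\end{proof}

\section{Proof of Theorem~\ref{dec}}\label{s6}

\subsection{Setup}
Fix a wave $F\ne0$ and $0<\epsilon<1$. Let $K$ be a large dyadic number, and put $\alpha=K^{-\epsilon/10}$. In this section implicit constants may depend on $d$ and $\epsilon$, but not on $K$ or $F$.

Consider a null hyperplane $H=\{b_\omega=c\}$, and tile $\omega^\perp$ by cubes of side $1/K$. Take the cubes of $\cD_K$ that meet $\{|b_\omega-c|\le1/K\}$, and group them according to the tile that contains $y_\omega$ of their center. We call the resulting sets the \emph{columns} of $H$.

The centers of two cubes in one column differ by $h(\omega,1)+O(1/K)$ for some $h\in\R$. Moreover, $b_{\omega'}((\omega,1))=-|\omega-\omega'|^2/2$. This has the following consequence.
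\begin{equation}\label{crossing}
\begin{gathered}
\text{If the directions of $H$ and $H'$ differ by at least $\alpha$, then each column of $H$}\\
\text{contains $O(\alpha^{-2})$ cubes that belong to columns of $H'$.}
\end{gathered}
\end{equation}

The next lemma assigns one direction to each cube, in such a way that all other directions see few collinear pairs. Fix a maximal $\alpha$-separated set $\mathcal O\subset S^{d-2}$.

\begin{lemma}\label{count}
Every $\mathcal T\subset\cD_K$ has a labelling $\tau\mapsto\omega(\tau)\in\mathcal O$ with the following property. Let $H$ be any null hyperplane, with direction $\omega$. For a column $\ell$ of $H$, let $m_\ell$ be the number of $\tau\in\ell\cap\mathcal T$ with $|\omega(\tau)-\omega|>2\alpha$. Then
\begin{equation}
\sum_\ell m_\ell^2\lesssim\alpha^{-4}(\log K)^2\,\#\mathcal T .
\end{equation}
\end{lemma}

\begin{proof}
Let $n=\#\mathcal T\ge1$. We select groups of cubes greedily. Suppose that there are a dyadic $m\ge1$ and a null hyperplane $H'$ with at least $n/m^2$ columns that each contain at least $m$ unselected cubes of $\mathcal T$. Select exactly $m$ such cubes from each of these columns, and call the result a group of type $m$. Label its cubes by a point of $\mathcal O$ within $\alpha$ of the direction of $H'$. Repeat for as long as possible, and label the remaining cubes arbitrarily.

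Only the $O(\log K)$ values $m\lesssim K$ occur. A group of type $m$ has at least $n/m$ cubes, so there are at most $m$ groups of type $m$. Together they consist of at most $n/m$ partial columns.

Now fix $H$. For every dyadic $m$, fewer than $n/m^2$ of its columns contain $m$ or more unselected cubes. So the sum of squares for the unselected cubes is $O(n\log K)$.

Next consider the cubes of type $m$ that are counted by the $m_\ell$. They come from hyperplanes $H'$ whose directions differ from $\omega$ by at least $\alpha$. By \eqref{crossing}, a column of $H$ contains $O(\alpha^{-2})$ cubes from each such group, and hence $O(\alpha^{-2}m)$ in all. By \eqref{crossing} with $H$ and $H'$ interchanged, all the columns of $H$ together contain $O(\alpha^{-2})$ cubes from each partial column, and hence $O(\alpha^{-2}n/m)$ in all. So the sum of squares for type $m$ is $O(\alpha^{-4}n)$. The triangle inequality in $\ell^2$ completes the proof.
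\end{proof}

For $\tau\in\cD_K$, let $\beta(\tau)$ be the least power of $2$ that is at least $\max(\|F_\tau\|_p,\,K^{-d}\max_{\tau'}\|F_{\tau'}\|_p)$. There are $O(\log K)$ nonempty classes $\mathcal T_\beta=\{\tau:\beta(\tau)=\beta\}$, and
\begin{equation}\label{classes}
\sum_\beta\beta^2\,\#\mathcal T_\beta\lesssim\sum_{\tau\in\cD_K}\|F_\tau\|_p^2 .
\end{equation}
Label each class by Lemma~\ref{count}.

For $\omega'\in\mathcal O$, tile $\R^d$ by planks, in which $b_{\omega'}$ ranges over an interval of length $\alpha^2$ and $y_{\omega'}$ over a cube of side $\alpha$. Intersect each plank with $[-1,1]^d$ and with the union of the cubes labelled $\omega'$. As $\omega'$ varies, these sets form a partition $\mathcal P_0$ of $[-1,1]^d$. The map $(a,b,y)\mapsto(\alpha a,b/\alpha,y)$ preserves $Q$. Hence each $P\in\mathcal P_0$ lies in a box of size $O(\alpha)$.

The classes and the partition are now fixed. For an arbitrary wave $G$, define
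\begin{equation}\label{G}
\begin{split}
\cG_R(G)={}&\sum_{\substack{K\le\rho\le K_*\\ \rho\text{ dyadic}}}\rho^\epsilon S_{\rho,R}(G)+\alpha^{-\epsilon}\Big(\sum_{P\in\mathcal P_0}\|G_P\|_{p,R}^2\Big)^{1/2}\\
&+K^\epsilon\sum_\beta(\#\mathcal T_\beta)^{\frac12-\frac1p}\Big(\sum_{\tau\in\mathcal T_\beta}\|G_\tau\|_{p,R}^p\Big)^{1/p}.
\end{split}
\end{equation}
Here $K_*=K_*(d,\epsilon,K)$ is taken to be at least as large as all the scales $R_k$ chosen below. As in \eqref{mink},
\begin{equation}\label{Gmink}
\big(\cG_\rho(G)^p*W_R\big)^{1/p}\lesssim\cG_R(G)\qquad(\rho\le R).
\end{equation}

\subsection{Waves near a null hyperplane}

\begin{lemma}\label{null}
If the frequencies of $G$ satisfy $|b_\omega-c|\le K^{-2}$, then $\|G\|_{p,R}\lesssim\cG_R(G)$ for $R\ge K^2$.
\end{lemma}

\begin{proof}
Write $G=G'+\sum_\beta G^\beta$. Here $G'$ comes from the cubes with $|\omega(\tau)-\omega|\le2\alpha$, and $G^\beta$ comes from the other cubes of $\mathcal T_\beta$.

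The function $G'$ is the sum of the $G_P$ belonging to $O(1)$ labels $\omega'$. Suppose that $|\zeta|\lesssim1$, $|b_\omega(\zeta)|\lesssim\alpha^2$ and $|y_\omega(\zeta)|\lesssim\alpha$. Then the same bounds hold for $\omega'$, since
\[
b_{\omega'}(\zeta)-b_\omega(\zeta)=(\omega\cdot\omega'-1)(\omega\cdot\zeta')+(\omega'-\omega)\cdot y_\omega(\zeta)=O(\alpha^2).
\]
This statement is symmetric in $\omega$ and $\omega'$. Applied to differences of frequencies, it shows that these $G_P$ satisfy the hypotheses of Lemma~\ref{std}(3) with $\delta=\alpha$. So $\|G'\|_{p,R}$ is controlled by the second term of \eqref{G}.

For $G^\beta$, apply Lemma~\ref{std}(3) with $\delta=1/K$ to decouple into the columns of $\{b_\omega=c\}$. Then apply Lemma~\ref{std}(2) in each column, followed by H\"older's inequality over the columns. This gives
\[
\|G^\beta\|_{p,R}\lesssim K^{\epsilon/2}\Big(\sum_\ell m_\ell^2\Big)^{\frac12-\frac1p}\Big(\sum_{\tau\in\mathcal T_\beta}\|G_\tau\|_{p,R}^p\Big)^{1/p}.
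\]
By Lemma~\ref{count} and the choice of $\alpha$, the sum over $\beta$ is controlled by the third term of \eqref{G}.
\end{proof}

\subsection{Broad-narrow analysis}

\begin{proposition}\label{induct}
For $0\le k\le d$ there is $R_k=R_k(d,\epsilon,K)$ with the following property. If the frequencies of $G$ lie within $1/R_k$ of a $k$-plane $\Pi$, then $\|G\|_{p,R}\lesssim\cG_R(G)$ for all $R\ge R_k$.
\end{proposition}

\begin{proof}
We induct on $k$. Every point lies on a null hyperplane, so for $k=0$ we may use Lemma~\ref{null} with $R_0=CK^2$. Let $k\ge1$. Take a dyadic $\rho\ge C_1R_{k-1}$, and put $R_k=\rho^{2^m}$. Here $C_1$ is a large constant, and $m$ is chosen at the end.

If $|\kappa(\Pi)|\le cK^{-2}$ with $c$ small, the claim follows from Lemmas~\ref{degen} and~\ref{null}. So assume that $|\kappa(\Pi)|>cK^{-2}$ and $G\ne0$.

Fix $z$, and put $c_\tau=\|G_\tau\|_{2,\rho}(z)$ for $\tau\in\cD_\rho$. Call $\tau$ \emph{significant} if $c_\tau\ge\rho^{-d}\max_{\tau'}c_{\tau'}$. For each significant $\tau$, choose $\xi_\tau\in\Pi$ within $1/\rho$ of $\tau$. Select significant cubes $\tau_0,\dots,\tau_k$ in turn. For $i\ge1$, choose $\tau_i$ to maximize the distance $h_i$ from $\xi_{\tau_i}$ to the affine span of the earlier points. Then $h_1\ge\dots\ge h_k$. Let $C_2$ be a large constant, with $C_1$ much larger than $C_2$.

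\subsubsection*{The narrow case: $h_k\le C_2/\rho$}
All the significant cubes lie within $O(C_2/\rho)$ of a $(k-1)$-plane $\Pi'$. Let $\chi$ be a smooth cutoff at scale $C_2/\rho$ in the directions normal to $\Pi'$. We take it equal to $1$ on the significant cubes and supported within $1/R_{k-1}$ of $\Pi'$.

The operator $\chi(D)$ is convolution in $x$ with a measure of mass $O(1)$ that decays rapidly at scale $\rho$. So it is bounded for the norms $\|\cdot\|_{r,\rho}$, and $\cG_\rho(\chi(D)G)\lesssim\cG_\rho(G)$. By Lemma~\ref{std}(1), $|(1-\chi(D))G|\lesssim\max_\tau c_\tau$ on $B(z,\rho)$. The induction hypothesis, applied to $\chi(D)G$, now gives
\[
\Big(\frac1{|B(z,\rho)|}\int_{B(z,\rho)}|G|^p\Big)^{1/p}\lesssim\|\chi(D)G\|_{p,\rho}(z)+\max_\tau c_\tau\lesssim\cG_\rho(G)(z).
\]

\subsubsection*{The broad case: $h_k>C_2/\rho$}
Write the vectors $\xi_{\tau_i}-\xi_{\tau_0}$ as the columns of a matrix, in their Gram--Schmidt basis. The matrix is triangular with diagonal entries $h_i$. By the greedy choice, the entries of its $i$th row are at most $h_i$ in modulus. If $C_2$ is large, changing the entries by $O(1/\rho)$ therefore changes the determinant by a factor of at most $2$. So $\tau_0,\dots,\tau_k$ are $\eta$-transverse with $\eta=cK^{-2}\rho^{-k}$. By Lemma~\ref{std}(1),
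\[
|G|\lesssim\rho^{2d}\prod_{i=0}^kc_{\tau_i}^{1/(k+1)}\quad\text{on }B(z,\rho).
\]

\subsubsection*{Combining the cases}
For every $z$, the average of $|G|^p$ over $B(z,\rho)$ is at most a constant times
\[
\cG_\rho(G)(z)^p+\rho^{2dp}\sum_{(\tau_0,\dots,\tau_k)}\ \prod_{i=0}^k\|G_{\tau_i}\|_{2,\rho}(z)^{\frac p{k+1}},
\]
where the sum is over the $\eta$-transverse tuples. Convolve with $W_R$. For the first term use \eqref{Gmink}. For the second use Proposition~\ref{multi}, together with $S_{\rho_j,R}(G)\le\rho_j^{-\epsilon}\cG_R(G)$. Since $\prod_{j<m}\rho_j^{-\epsilon2^{-j-1}}=\rho^{-m\epsilon/2}$, we obtain
\[
\|G\|_{p,R}\lesssim\big(1+C(\rho,K)\rho^{-m\epsilon/2}\big)\cG_R(G),
\]
with $C(\rho,K)$ independent of $m$. Choose $m$ so that $C(\rho,K)\rho^{-m\epsilon/2}\le1$.
\end{proof}

\subsection{Conclusion}
Apply Proposition~\ref{induct} with $k=d$ and $G=F$, and take the mean $L^p$ norm in $z$. By Minkowski's inequality, $\|F\|_p$ is at most a constant times \eqref{G}, with $\|\cdot\|_p$ in place of $\|\cdot\|_{p,R}$. By \eqref{classes}, the third term is then at most
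\[
K^\epsilon\sum_\beta\beta\,(\#\mathcal T_\beta)^{1/2}\lesssim K^{2\epsilon}\Big(\sum_{\tau\in\cD_K}\|F_\tau\|_p^2\Big)^{1/2}.
\]
Since $\sum_\rho\rho^{-\epsilon}\lesssim1$, it follows that
\[
\|F\|_p\le C_{d,\epsilon}\,\lambda^{2\epsilon}\Big(\sum_{P\in\mathcal P}\|F_P\|_p^2\Big)^{1/2}
\]
for at least one of the following choices:
\begin{itemize}
\item $\mathcal P$ is the partition of $[-1,1]^d$ induced by $\cD_\rho$, and $\lambda=\rho\in[K,K_*]$;
\item $\mathcal P=\mathcal P_0$ and $\lambda=c/\alpha$.
\end{itemize}
In both cases every $P$ lies in a box of size $1/\lambda$. The number of sets $P$, and the number of convex pieces in each, are bounded in terms of $d,\epsilon,K$. Finally, choose $K$ so large that $\lambda\ge K_0$ and $\lambda^\epsilon\ge C_{d,\epsilon}$ in both cases. This proves Theorem~\ref{dec}, with $3\epsilon$ in place of $\epsilon$. \qed

\end{document}
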